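\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{claim}{Claim}[thm]
\renewcommand{\labelenumi}{(\roman{enumi})}
\newcommand\Cpx{{\mathbf C}}
\newcommand\Eb{{\mathbf E}}
\newcommand\Pb{{\mathbf P}}
\newcommand\Ac{{\mathcal A}}
\newcommand\Lc{{\mathcal L}}
\newcommand\Mc{{\mathcal M}}
\newcommand\Nc{{\mathcal N}}
\newcommand\Oc{{\mathcal O}}
\newcommand\Sc{{\mathcal S}}
\newcommand\Tc{{\mathcal T}}
\newcommand\df{{\mathfrak d}}
\newcommand\nf{{\mathfrak n}}
\newcommand\pf{{\mathfrak p}}
\newcommand\eps{\epsilon}
\newcommand\HS{{\mathrm{HS}}}
\DeclareMathOperator\Lat{Lat}
\DeclareMathOperator\tr{tr}
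\DeclareMathOperator\Tr{Tr}
\DeclareMathOperator\sgn{sgn}

\begin{document}

\title{The Invariant Subspace Lattice of an R--diagonal Operator}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $\Mc$ be a von Neumann algebra with a faithful normal tracial state $\tau$, and let $x\in\Mc$. The projections $p\in\Mc$ satisfying $xp=pxp$ form a lattice, $\Lat_\Mc(x)$. Whether this lattice must contain anything besides $0$ and $1$ is the invariant subspace problem relative to $\Mc$; a recent preprint~\cite{O} gives a negative answer in the hyperfinite II$_1$--factor. For specific operators, one would like to know the whole lattice. In this paper we determine it, and also the lattice of hyperinvariant subspaces, for all operators in the following class of Nica and Speicher~\cite{NS}.

\begin{defi}
An operator is \emph{R--diagonal} if it has the $*$--distribution of $uh$, where $u$ is a Haar unitary and $h\ge0$ is $*$--free from $u$.
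\end{defi}

\noindent
Examples are Voiculescu's circular operator, the circular free Poisson operators, sums of free Haar unitaries, and $ua$ for any $a$ that is $*$--free from $u$. An R--diagonal operator is normal only when $h$ is a scalar.

Dykema and Haagerup~\cite{DH1} found a continuous family of invariant projections for each circular free Poisson operator, corresponding to the disks centered at the origin. \'Sniady and Speicher~\cite{SS} extended this to all R--diagonal operators. Disks were replaced by arbitrary Borel sets $B$ in~\cite{DH2}, for DT--operators, and then by Haagerup and Schultz~\cite{HS}, who constructed a hyperinvariant projection $P(B)$ for every element of a II$_1$--factor. For R--diagonal operators, all the projections obtained in these papers are of the form $P(B)$; angles between them are studied in~\cite{DK}. For the quasinilpotent DT--operator, a chain of hyperinvariant subspaces that is invisible to the Brown measure was found in~\cite{DH3}.

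We show that a nonnormal R--diagonal operator $x$ has many more invariant projections, and we list them all. Let $\mu$ be the Brown measure of $x$, and let $\nu_p$ be the Brown measure of $pxp$, normalized to have total mass $\tau(p)$. Suppose for now that $\ker x=0$. Then
\begin{enumerate}
\item for every measure $\nu$ with $0\le\nu\le\mu$, there is exactly one invariant projection $p\in W^*(x)$ with $\nu_p=\nu$;
\item the resulting bijection is an isomorphism of lattices, and a homeomorphism from the weak topology on measures to the strong operator topology;
\item every invariant projection in $W^*(x)$ is hyperinvariant.
\end{enumerate}
The projection $P(B)$ corresponds to $\nu=\mu|_B$. Taking instead $\nu=t\mu$, $0<t<1$, gives a continuous family of hyperinvariant subspaces such that every restriction and every quotient has the same Brown measure as $x$. Nothing is assumed about the distribution of $|x|$, which may have atoms and gaps. Theorem~\ref{thm:main} also describes the effect of a kernel, and allows an ambient algebra larger than $W^*(x)$.

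The main point is uniqueness; existence follows from uniqueness in an ultrapower. Two invariant projections with the same Brown measure are joined by a Lipschitz path of invariant projections, which on some small scale is almost a geodesic for the trace norm. A geodesic forces a subquotient of $x$ to be an orthogonal direct sum, and a volume estimate shows that this is too improbable in a matrix model whose potential is convex. A general R--diagonal operator is not given by such a model, but its subquotients belonging to thin annuli are.

The passage to small scales is modeled on metric differentiation~\cite{Ki}. Estimating volumes of microstates through the triangular form is an idea of \'Sniady~\cite{Sn}, and regularized Jacobians are used in a similar way by Jung~\cite{J}. The radial triangular form of an R--diagonal operator goes back to~\cite{DH1} and~\cite{SS}; we need a matrix version of it. The smoothing effect of thin annuli is an instance of the superconvergence of Bercovici and Voiculescu~\cite{BV}.

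In~\S\ref{sec:op}, we produce the approximate geodesic, for a general operator. In~\S\ref{sec:gauss}, we show that a Gaussian random matrix is very unlikely to admit one. In~\S\ref{sec:convex}, these results are combined to prove uniqueness for operators having a convex matrix model. In~\S\ref{sec:tri}, we find such models for the thin radial subquotients of an R--diagonal operator. The classification is completed in~\S\ref{sec:main}.

\section{Invariant projections having the same Brown measure}
\label{sec:op}

Let $\Nc$ be a von Neumann algebra with a faithful normal tracial state $\tau$, and fix $x\in\Nc$. Its Brown measure $\mu$ is determined by
\[
\log\Delta(x-w)=\int\log|z-w|\,d\mu(z),
\]
where $\Delta$ is the Fuglede--Kadison determinant, and the barycenter of $\mu$ is $\tau(x)$; see~\cite{Br}. If $r\le r'$ belong to $\Lat_\Nc(x)$, we call $e=r'-r$ \emph{semi-invariant}. We let $\nu_e$ be $\tau(e)$ times the Brown measure of $exe$ in $e\Nc e$. The determinant of a triangular operator is the product of those of its diagonal blocks, weighted by their traces~\cite{Br}, so
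\[
\nu_{r'}=\nu_r+\nu_e.
\]

By~\cite[Theorem 1.1]{HS}, for every Borel set $B$ there is a largest $P(B)\in\Lat_\Nc(x)$ whose measure is carried by $B$. Moreover, $\nu_{P(B)}=\mu|_B$ and $P(B)$ is hyperinvariant. In particular, $P(B)$ lies in $W^*(x)$ and does not change when $\Nc$ is enlarged. (The case of general $\Nc$ follows by embedding it in a II$_1$--factor.) We write $p_B=p\wedge P(B)$.

\begin{lemma}\label{lem:lattice}
Let $p,q\in\Lat_\Nc(x)$.
\begin{enumerate}
\item $\nu_{p_B}=\nu_p|_B$.
\item If $\nu_p$ is carried by the union of countably many Borel sets $B_i$, then $p=\bigvee_ip_{B_i}$.
\item If $\nu_p\perp\nu_q$, then $p\wedge q=0$ and $\nu_{p\vee q}=\nu_p+\nu_q$.
\end{enumerate}
\end{lemma}
\begin{proof}
The Haagerup--Schultz projection of $pxp$ for $B$ is $x$--invariant and has measure $\nu_p|_B$, so it lies below $p_B$. Since $\nu_{p_B}\le\mu|_B$, maximality gives equality. This is~(i). In~(ii), the measure of the join dominates every $\nu_p|_{B_i}$, so the join has trace at least $\tau(p)$. In~(iii), $\nu_{p\wedge q}$ lies below both measures and $\nu_{p\vee q}$ lies above both, while $\tau(p\vee q)\le\tau(p)+\tau(q)$.
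\end{proof}

Let $\omega$ be a free ultrafilter on the natural numbers, and let $\Nc^\omega$ be the tracial ultrapower.

\begin{lemma}\label{lem:limit}
If $p_k\in\Lat_\Nc(x)$ and $\nu_{p_k}\to\nu$ weakly, then $p=(p_k)\in\Nc^\omega$ is invariant and $\nu_p=\nu$.
\end{lemma}
\begin{proof}
Invariance is clear. For almost every $w$, the function $\log|z-w|$ belongs to $L^1(\mu)$. For such $w$, its integral against $\nu_{p_k}$ converges to its integral against $\nu$, because $\nu_{p_k}\le\mu$. Since $2\log\Delta(y)=\inf_{\eta>0}\tau(\log(y^*y+\eta))$, we obtain
\[
\int\log|z-w|\,d\nu_p\ge\int\log|z-w|\,d\nu,
\]
and the same inequality for $\nu_{1-p}$ and $\mu-\nu$. The sum of the two inequalities is an equality. Hence $\nu_p$ and $\nu$ have the same potential almost everywhere.
\end{proof}

We next examine equality in the triangle inequality for $\|y\|_1=\tau(|y|)$.

\begin{lemma}\label{lem:geodesic}
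Let $p_0,p_1,p_2$ be projections of equal trace such that
\[
\|p_0-p_2\|_1=\|p_0-p_1\|_1+\|p_1-p_2\|_1.
\]
Then $e_1=(p_0\vee p_1)-p_1$ and $e_2=(p_2\vee p_1)-p_1$ are orthogonal. Moreover, $2\tau(e_1)\ge\|p_0-p_1\|_1$ and $2\tau(e_2)\ge\|p_1-p_2\|_1$.
\end{lemma}
\begin{proof}
Put $d_1=p_0-p_1$, $d_2=p_1-p_2$ and $v=\sgn(d_1+d_2)$. The hypothesis gives $\tau(vd_i)=\|d_i\|_1$. Thus $v=\pm1$ on the ranges of the positive and negative parts of $d_i$, and $vd_i=d_iv=|d_i|$. If $f$ is the support of $d_1$, then $vf=fv=\sgn d_1$.

For any two projections, $p-q$ anticommutes with $p+q-1$. Hence $v$ anticommutes with $s=p_0+p_2-1$, and $\sgn d_1$ anticommutes with $p_0+p_1-1=s+d_2$. Therefore
\[
0=f\bigl(v(s+d_2)+(s+d_2)v\bigr)f=2f|d_2|f,
\]
so $d_1d_2=0$. Now $e_1$ and $e_2$ are the range projections of $d_1p_0$ and $d_2p_2$, so they are orthogonal. Finally, $|d_1|\le(p_0\vee p_1)-(p_0\wedge p_1)$, which has trace $2\tau(e_1)$, and similarly for $d_2$.
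\end{proof}

\begin{defi}
Projections $p_0,p_1,p_2$ form a \emph{$(c,\delta)$--triple} if their traces differ by less than $\delta$, if $\|p_0-p_1\|_1>c$ and $\|p_1-p_2\|_1>c$, and if
\[
\|p_0-p_1\|_1+\|p_1-p_2\|_1<\|p_0-p_2\|_1+\delta.
\]
In a corner or a matrix algebra, these conditions refer to the normalized trace.
\end{defi}

\begin{prop}\label{prop:triple}
Suppose that $\mu$ has a bounded density and that $\nu_p=\nu_q$ for two distinct $p,q\in\Lat_\Nc(x)$. Then there are $c,L>0$ with the following property. For every $\delta>0$, there is a nonzero semi-invariant $e$ such that the support of $\nu_e$ has diameter at most $L\tau(e)^{1/2}$, and $exe$ has a $(c,\delta)$--triple of invariant projections in $e\Nc e$.
\end{prop}
\begin{proof}
Let $\Lambda$ bound the density. For a Borel set $B$, put $g(B)=q_B\vee p_{\Cpx\setminus B}$. By Lemma~\ref{lem:lattice}, these invariant projections all have the same trace.

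Take a half-open square $Q_0$ containing the spectrum of $x$, and bisect it repeatedly, alternating vertical and horizontal cuts. Order the $2^k$ rectangles of generation $k$ lexicographically. For such a rectangle $Q$, let $B$ be the union of its predecessors, and put
\[
\ell(Q)=\|g(B\cup Q)-g(B)\|_1,\qquad r=q_B\vee p_{\Cpx\setminus(B\cup Q)},\qquad e=(r\vee P(Q))-r.
\]
By Lemma~\ref{lem:lattice}, $\nu_e=\mu|_Q$. If $Q'$ and $Q''$ are the halves of $Q$, in order, then the projections
\begin{equation}\label{eq:three}
g(B),\qquad g(B\cup Q'),\qquad g(B\cup Q)
\end{equation}
lie between $r$ and $r+e$. Writing $|Q|$ for area, we have
\[
\ell(Q)\le\mu(Q)\le\Lambda|Q|,\qquad\ell(Q)\le\ell(Q')+\ell(Q''),\qquad\ell(Q_0)=\|p-q\|_1.
\]

Let $\phi_k$ be the function equal to $\ell(Q)/|Q|$ on each $Q$ of generation $k$. These functions form a bounded submartingale on $Q_0$, so $\|\phi_{k+1}-\phi_k\|_{L^1}\to0$. Put $b=\|p-q\|_1/(2|Q_0|)$. Since $\int\phi_k\ge2b|Q_0|$, the set $\{\phi_k\ge b\}$ has area at least $b|Q_0|/\Lambda$. Hence, given $0<\eta<\min(b/2,b\delta)$, there is a rectangle $Q$ of some generation $k$ on which $\phi_k\ge b$ and $|\phi_{k+1}-\phi_k|\le\eta$. For this rectangle,
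\begin{gather*}
b|Q|\le\tau(e)\le\Lambda|Q|,\qquad\ell(Q'),\ell(Q'')>b|Q|/4,\\
\ell(Q')+\ell(Q'')-\ell(Q)\le\eta|Q|.
\end{gather*}
Subtracting $r$ from~\eqref{eq:three} gives the required triple, with $c=b/(4\Lambda)$ and $L=(3/b)^{1/2}$.
\end{proof}

\section{Gaussian matrices with three almost invariant subspaces}
\label{sec:gauss}

On $M_k=M_k(\Cpx)$, the norm $\|\cdot\|_2$ refers to the normalized trace $\tr$, while $\|A\|_\HS^2=\Tr(A^*A)$. Fix $\kappa>0$, and let $\gamma_k$ be the probability measure on $M_k$ with density proportional to $\exp(-\kappa k\|A\|_\HS^2)$. Let $\Tc_k(c,\delta)$ be the set of $A\in M_k$ for which there is a $(c,\delta)$--triple $P_0,P_1,P_2$ with $\|(1-P_i)AP_i\|_2<\delta$ for $i=0,1,2$.

\begin{prop}\label{prop:gauss}
For all $c,C>0$, there is $\delta>0$ such that
\[
\limsup_{k\to\infty}k^{-2}\log\gamma_k(\Tc_k(c,\delta))\le-C.
\]
\end{prop}
\begin{proof}
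Choose $R$ so that $\gamma_k(\|A\|_2>R)\le e^{-Ck^2}$. For a decomposition $E=(E_0,\ldots,E_3)$ of the identity into orthogonal projections, put
\[
\Pi_E(A)=\sum E_iAE_j\qquad(1\le i\le3,\ 0\le j\le2,\ i\ne j).
\]
This vanishes if and only if $E_0$, $E_0+E_1$ and $E_0+E_2$ are invariant for $A$.

\begin{claim}
Given $\eps,\theta\in(0,1)$, there is $\delta>0$ such that the following holds for all $k$. If $A\in\Tc_k(c,\delta)$ and $\|A\|_2\le R$, then there are $E$ and $Y$ with
\[
\tr E_1,\tr E_2\ge c/3,\quad\operatorname{rank}Y\le\theta k,\quad\|Y\|_2\le R,\quad\|\Pi_E(A)-Y\|_2\le\eps.
\]
\end{claim}
\begin{proof}
Otherwise take counterexamples $A^{(l)}$ with $\delta_l\to0$, and pass to the tracial ultraproduct of the matrix algebras. Truncating the singular values of $A^{(l)}$ at level $t$ changes it by a matrix of relative rank at most $R^2/t^2$. The resulting elements of the ultraproduct therefore converge in measure, as $t\to\infty$, to an affiliated operator $a$. For bounded $b=(B_l)$ and $b'=(B'_l)$, we have $bab'=0$ if and only if $B_lA^{(l)}B'_l\to0$ in measure along $\omega$.

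The triples thus give projections $p_0,p_1,p_2$ as in Lemma~\ref{lem:geodesic}, with $(1-p_i)ap_i=0$. In the algebra of affiliated operators, $p\vee q$ generates the same right ideal as $p$ and $q$ together. So joins of invariant projections are invariant. Put $e_0=p_1$, take $e_1,e_2$ from Lemma~\ref{lem:geodesic}, and let $e_3=1-e_0-e_1-e_2$. Then $e_0$, $e_0+e_1$ and $e_0+e_2$ are invariant, and $\tau(e_1),\tau(e_2)\ge c/2$.

Lift the $e_i$ to decompositions $E^{(l)}$. Then $\Pi_{E^{(l)}}(A^{(l)})\to0$ in measure along $\omega$. Taking for $Y$ the part of this matrix with singular values exceeding $\eps$ gives a contradiction.
\end{proof}

Below, $C_1,C_2,\ldots$ do not depend on $\eps$ or $k$. Fix the ranks $k_i$ of the $E_i$, for which there are polynomially many choices, and put $d=\sum_{i<j}k_ik_j$. The range of $\Pi_E$ has complex dimension $d+k_1k_2$.

By Szarek's estimate~\cite{Sz}, the projections of rank $j$ in $M_k$ have an $\eps$--net in operator norm with at most $(C_1/\eps)^{2j(k-j)}$ elements. Applying this three times, the decompositions $E$ have an $\eps$--net with at most $(C_2/\eps)^{2d}$ elements. Similarly, the possible matrices $Y$ have an $\eps$--net in $\|\cdot\|_2$ with at most $(C_3/\eps)^{4\theta k^2}$ elements: first choose a projection of rank $\lfloor\theta k\rfloor$ containing the range, and then a point in a Euclidean ball of real dimension at most $2\theta k^2$.

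Each $A$ in the claim satisfies $\|\Pi_E(A)-Y\|_2\le C_4\eps$ for some $E$ and $Y$ in these nets. For fixed $E$ and $Y$, Markov's inequality applied to $\exp(-\kappa k\eps^{-2}\|\Pi_E(A)-Y\|_\HS^2)$ bounds the probability of this event by
\[
e^{\kappa C_4^2k^2}\eps^{2(d+k_1k_2)}.
\]
The total probability is therefore at most $C_5^{k^2}\eps^{(2c^2/9-4\theta)k^2}$. Take $\theta=c^2/36$, and then take $\eps$ small.
\end{proof}

\section{Convex matrix models}
\label{sec:convex}

In this section we show that an operator with a sufficiently regular matrix model cannot satisfy the hypotheses of Proposition~\ref{prop:triple}. The model is required to see the projections of the ambient algebra.

\begin{defi}\label{def:model}
Let $x\in\Nc$, let $y$ be a finite family of projections in $\Nc$, and let $\Oc$ be a neighborhood of the joint $*$--distribution of $(x,y)$. Let $\Gamma_n(y,\Oc,R)$ be the set of $X\in M_n$ with $\|X\|\le R$ for which there is a family $Y$ of projections such that the $*$--distribution of $(X,Y)$ lies in $\Oc$. Random matrices $X_n$ \emph{model $x$ in $\Nc$} if, for some $R$ and all $y$ and $\Oc$,
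\[
\Pb\bigl(X_n\in\Gamma_n(y,\Oc,R)\bigr)\to1.
\]
The model is \emph{convex} if $X_n$ has density
\[
Z_n^{-1}|\det X|^{2\alpha n}e^{-nW_n(X)},
\]
where $W_n$ is smooth and invariant under unitary conjugation, $\nabla W_n(0)=0$, and the functions $W_n-\kappa\|\cdot\|_\HS^2$ and $\kappa'\|\cdot\|_\HS^2-W_n$ are convex. Here $\alpha\ge0$ and $\kappa,\kappa'>0$ do not depend on $n$.
\end{defi}

In a convex model,
\begin{equation}\label{eq:lip}
|W_n(X)-W_n(X')|\le2\kappa'n\max(\|X\|_2,\|X'\|_2)\,\|X-X'\|_2.
\end{equation}

\begin{notation}\label{not:blocks}
Given block sizes $n=n_1+\cdots+n_N$, let $\df$, $\nf$ and $\nf^*$ be the block diagonal, strictly block upper triangular and strictly block lower triangular matrices. Put $\pf=\df+\nf$, and write $X=X_++X_-$ according to $M_n=\pf\oplus\nf^*$. The diagonal blocks of $A$ are $A_1,\ldots,A_N$.

Let $\mathcal F$ be the quotient of $U(n)$ by the block diagonal unitaries. Give it the invariant measure for which the chart $\nf^*\ni K\mapsto e^{K-K^*}$ has Jacobian $1$ at $0$, and let $v_n$ be its total mass. Put
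\[
\mathcal D(A)=\prod_{i<j}|\det(A_j\otimes1-1\otimes A_i)|^2.
\]
\end{notation}

We use the block Schur and QR integration formulas
\begin{align}
\binom n{n_1,\ldots,n_N}\int_{M_n}\phi(X)\,dX&=v_n\int_\pf\phi(A)\mathcal D(A)\,dA,\label{eq:schur}\\
\int_{M_n}\phi(X)\,dX&=v_n\int_\pf\phi(A)\prod_{i<j}|\det A_i|^{2n_j}\,dA.\label{eq:qr}
\end{align}
Here $\phi\ge0$ is invariant under unitary conjugation in~\eqref{eq:schur}, and under left multiplication by unitaries in~\eqref{eq:qr}. Both follow from the area formula. Indeed, modulo $\pf$, the derivatives of $(U,A)\mapsto UAU^*$ and $(U,A)\mapsto UA$ are the block triangular maps $K\mapsto[K,A]_-$ and $K\mapsto(KA)_-$. The multinomial coefficient counts the invariant flags of a generic matrix.

\begin{thm}\label{thm:convex}
Suppose that $x$ has a convex model in $\Nc$ and that its Brown measure has a bounded density. If $p,q\in\Lat_\Nc(x)$ and $\nu_p=\nu_q$, then $p=q$.
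\end{thm}
\begin{proof}
Suppose $p\ne q$, and take $c,L$ from Proposition~\ref{prop:triple}. By Proposition~\ref{prop:gauss}, there is $\delta>0$ with
\begin{equation}\label{eq:contra}
\limsup_{k\to\infty}k^{-2}\log\gamma_k(\Tc_k(c,\delta))<-\kappa'(L^2+1/\kappa).
\end{equation}
Take the corresponding $e=r'-r$ and its triple, and put $m=\tau(e)$.

Fix a square grid of mesh $\theta$. Split $r$ and $1-r'$ by the Haagerup--Schultz projections of $rxr$ and $(1-r')x(1-r')$ for increasing unions of grid squares. We obtain nonzero orthogonal projections $e_1,\ldots,e_N$ with sum $1$ and with invariant partial sums. One of them, $e_{j_0}$, is $e$, and the measure of each of the others is carried by a grid square. Put $m_j=\tau(e_j)$ and $\nu_j=\nu_{e_j}$, and let $\lambda_j=\tau(e_jx)/m_j$ be the barycenter of $\nu_j$. Define
\begin{align*}
\Xi&=2\alpha\int\log|z|\,d\mu+2\sum_{i<j}\iint\log|z-w|\,d\nu_i(z)\,d\nu_j(w),\\
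\Theta&=\kappa'\sum_j\Bigl(\int|z-\lambda_j|^2\,d\nu_j+\frac{m_j^2}\kappa\Bigr).
\end{align*}
Since $\mu$ has a bounded density, $\Xi$ is finite and
\begin{equation}\label{eq:Theta}
\Theta\le\kappa'(L^2+1/\kappa)m^2+O(\theta^2).
\end{equation}

Take block sizes $n_j=m_jn+O(1)$, and put $k=n_{j_0}$ and $\bar A=\bigoplus_j\lambda_j1_{n_j}$. For $A\in\df$, let
\[
J(A)=\int_\nf e^{-nW_n(A+B)}\,dB.
\]
The function $\log J+\kappa n\|\cdot\|_\HS^2$ is concave, by Pr\'ekopa's theorem that marginals of log-concave functions are log-concave. The function $\log J+\kappa'n\|\cdot\|_\HS^2$ is convex, by H\"older's inequality. Also, $J$ is invariant under conjugation by block diagonal unitaries. Averaging over these unitaries gives
\begin{equation}\label{eq:Jup}
J(A)\le J(\bar A)e^{-\kappa n\|A-\bar A\|_\HS^2}\qquad\text{if }\tr A_j=\lambda_j\text{ for all }j.
\end{equation}
For a random $A\in\df$ with mean $\bar A$, Jensen's inequality gives
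\begin{equation}\label{eq:Jlow}
\Eb\log J(A)\ge\log J(\bar A)-\kappa'n\,\Eb\|A-\bar A\|_\HS^2.
\end{equation}
We shall compare $Z_n$ with
\[
Z_n^0=v_nJ(\bar A)\,e^{\Xi n^2}\prod_j(\pi/\kappa n)^{n_j^2}.
\]

\begin{claim}\label{claim:lower}
$Z_n\ge Z_n^0\,e^{-(\Theta+o(1))n^2}$.
\end{claim}
\begin{proof}
Put $F(A)=|\det A|^{2\alpha n}\mathcal D(A)$. By~\eqref{eq:schur}, $N^nZ_n\ge v_n\int_\df JF$. Let $D$ be a diagonal matrix with independent entries, those in block $j$ having law $\nu_j/m_j$. Let $G\in\df$ be independent of $D$, with independent centered complex Gaussian entries of variance $1/(\kappa n)$. Apply Jensen's inequality with the Gaussian density centered at $D$, and then average over $D$. This gives
\[
\log\int_\df JF\ge\Eb\log J(D+G)+\Eb\log F(D+G)+\sum_jn_j^2\log(\pi e/\kappa n).
\]
By~\eqref{eq:Jlow}, the first term is at least $\log J(\bar A)-(\Theta+o(1))n^2$. The function $\zeta\mapsto\log F(D+\zeta G)$ is subharmonic, and the law of $G$ is invariant under multiplication by complex numbers of modulus one. So the second term is at least $\Eb\log F(D)=(\Xi+o(1))n^2$.
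\end{proof}

\begin{claim}\label{claim:upper}
For every $\beta>0$ and all large $n$, $Z_n\le Z_n^0\,e^{\beta n^2}\gamma_k(\Tc_k(c,\delta))$.
\end{claim}
\begin{proof}
We choose $\eta>0$ small, then $\eps>0$ small, and then a small neighborhood $\Oc$ of the $*$--distribution of $(x,y)$, where $y$ consists of the $e_j$ and the triple. Write $\Gamma_n=\Gamma_n(y,\Oc,R)$. The constants in $O(\eps)$ and $O(\eps^2)$ may depend on $\eta$ and the $e_j$, but not on $n$.

Let $\Sc$ be the set of $A\in\pf$ such that
\[
\|A\|_2\le R+1,\qquad|\tr A_j-\lambda_j|\le\eta\ \text{ for all }j,\qquad(n/k)^{1/2}(A_{j_0}-\lambda_{j_0})\in\Tc_k(c,\delta).
\]
For $A\in\Sc$, add scalars to the diagonal blocks to make their traces equal to $\lambda_j$. By~\eqref{eq:lip}, this changes $nW_n(A)$ by at most $C\eta n^2$, with $C$ independent of $\eta$ and $n$. Integrating over $\nf$ and using~\eqref{eq:Jup}, we get, after increasing $C$,
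\begin{equation}\label{eq:intS}
\int_\Sc e^{-nW_n}\le e^{C\eta n^2}J(\bar A)\,\gamma_k(\Tc_k(c,\delta))\prod_j(\pi/\kappa n)^{n_j^2}.
\end{equation}

Let $d=\dim_\Cpx\nf^*$, and consider the probability density
\[
g_\eps(B)=(n/\pi\eps^2)^d\exp(-n\eps^{-2}\|B\|_\HS^2)
\]
on $\nf^*$. Define
\[
I(X)=\int_{\mathcal F}g_\eps\bigl((U^*XU)_-\bigr)\,\bigl(1_\Sc\,e^{-nW_n}\bigr)\bigl((U^*XU)_+\bigr)\,dU.
\]
This function is invariant under unitary conjugation, and by Fubini's theorem
\begin{equation}\label{eq:fubini}
\int_{M_n}I(X)\,dX=v_n\int_\Sc e^{-nW_n}.
\end{equation}

We bound $I(X)$ from below for $X\in\Gamma_n$. After a small perturbation of the approximating projections and a unitary conjugation, we may suppose that the $e_j$ are approximated by the block projections, that the triple is approximated by projections in block $j_0$, and that $\|X_-\|_2\le\eps^2$. Define $\Lc:\nf^*\to\nf^*$ by $\Lc K=[X_+,K]_-$. If $\|K\|\le3\eps/\eta$ and $U=e^{K-K^*}$, then
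\[
\|(U^*XU)_--\Lc K\|_2=O(\eps^2),\qquad\|\Lc K\|_2=O(\eps),\qquad\|(U^*XU)_+-X\|_2=O(\eps).
\]
In particular, $(U^*XU)_+\in\Sc$, and $g_\eps((U^*XU)_-)\ge e^{-O(\eps)n^2}g_\eps(\Lc K)$.

On this ball of $K$'s, the chart is injective and has Jacobian at least $e^{-O(\eps)n^2}$. To see this, realize $\mathcal F$ as the unitary orbit of $\bigoplus_jj1_{n_j}$. For the Hilbert--Schmidt norms, the derivative of the chart at $0$ is bounded below, and its derivative at $K$ differs from that at $0$ by $O(\|K\|)$, uniformly in $n$. Using~\eqref{eq:lip}, we obtain
\begin{align*}
I(X)&\ge e^{-nW_n(X)-O(\eps)n^2}\int_{\|K\|\le3\eps/\eta}g_\eps(\Lc K)\,e^{-n\eps^{-2}\eta^2\|K\|_\HS^2}\,dK\\
&\ge\tfrac12\,e^{-nW_n(X)-O(\eps)n^2}\det(\Lc^*\Lc+\eta^2)^{-1}.
\end{align*}
For the last step, the Gaussian measure being integrated has covariance at most $\eps^2/(\eta^2n)$. By Anderson's inequality, it gives the ball at least the probability that an $n\times n$ matrix of independent complex Gaussians of variance $1/n$ has norm at most $3$.

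It remains to estimate the determinant. In $\Nc\bar\otimes\Nc^{\rm op}$, let
\[
E=\sum_{i<j}e_j\otimes e_i^{\rm op},\qquad l=E(x\otimes1-1\otimes x^{\rm op})E.
\]
The moments of $\Lc^*\Lc$ are sums of products of two traces of words in the blocks of $X$, and $\|\Lc\|\le2NR$. Hence $n^{-2}\log\det(\Lc^*\Lc+\eta^2)$ is as close as we wish to $(\tau\otimes\tau)(E\log(l^*l+\eta^2))$, if $\Oc$ is small. The operator $l$ is triangular, with diagonal blocks $e_jxe_j\otimes1-1\otimes(e_ixe_i)^{\rm op}$. By Schultz's spectral mapping theorem~\cite[Theorem 7.1]{Sc}, the Brown measure of $b\otimes1-1\otimes b'$ is the image of the product of the Brown measures of $b$ and $b'$ under $(z,w)\mapsto z-w$. Therefore
\[
\lim_{\eta\to0}(\tau\otimes\tau)\bigl(E\log(l^*l+\eta^2)\bigr)=2\sum_{i<j}\iint\log|z-w|\,d\nu_i\,d\nu_j.
\]
In the same way, $|\det X|^2\le\det(X^*X+\eta^2)$, and $\tau(\log(x^*x+\eta^2))\to2\int\log|z|\,d\mu$. With $\eta$, $\eps$ and $\Oc$ suitably chosen, it follows that
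\[
|\det X|^{2\alpha n}e^{-nW_n(X)}\le e^{(\Xi+\beta/2)n^2}I(X)\qquad(X\in\Gamma_n).
\]
For large $n$, the integral of the left side over $\Gamma_n$ is at least $Z_n/2$. Now apply~\eqref{eq:fubini} and~\eqref{eq:intS}.
\end{proof}

Since $k/n\to m$, the two claims show that the left side of~\eqref{eq:contra} is at least $-\Theta/m^2$. By~\eqref{eq:Theta}, this contradicts~\eqref{eq:contra} when $\theta$ is small.
\end{proof}

\section{Triangular matrix models for R--diagonal elements}
\label{sec:tri}

From now on, $\Ac$ is a tracial von Neumann algebra that embeds, preserving the trace, in an ultrapower of the hyperfinite II$_1$--factor. We take $a\in\Ac$ with $|a|$ not a scalar, and a Haar unitary $u$, and put
\begin{equation}\label{eq:setting}
\Mc=W^*(u)*\Ac,\qquad x=ua.
\end{equation}
Then $x$ is R--diagonal. Every nonnormal R--diagonal $*$--distribution occurs in this way, with $\Ac$ abelian.

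Let $t_0$ be the trace of the support of $|a|$, and let $S$ be the $S$--transform of $a^*a$. We use the following results of Haagerup and Larsen~\cite[Theorem 4.4]{HL}. The function $S$ is analytic near $(-t_0,0]$, and is positive with $S'<0$ on $(-t_0,0)$. The Brown measure $\mu$ of $x$ is rotation invariant, and with $\rho(s)=S(-s)^{-1/2}$,
\begin{equation}\label{eq:HL}
\mu(\{0\})=1-t_0,\qquad\mu(\{|z|>\rho(s)\})=s\quad(0\le s<t_0).
\end{equation}
In particular, $\mu$ has a bounded density on each annulus $\rho(s')\le|z|\le\rho(s)$ with $0<s<s'<t_0$. Put $r_s=P(\{|z|>\rho(s)\})$.

A random matrix is \emph{bi-invariant} if its law is unchanged by left and right multiplication by unitaries. It then has the law of $UHV$, where $H$ is the diagonal matrix of its ordered singular values, and $U,V$ are Haar distributed, with $U,H,V$ independent.

\begin{prop}\label{prop:radial}
Let $0<s<s+m<t_0$ and $e=r_{s+m}-r_s$. Then $exe$ is R--diagonal, the distribution $\sigma$ of $|exe|^2$ has $S$--transform $S(-s+mz)$, and $exe$ is modeled in $e\Mc^\omega e$ by bi-invariant random matrices.
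\end{prop}
\begin{proof}
Let $H_n$ be diagonal, with entries equal to the quantiles of $|a|$ plus independent uniform variables in $(0,1/n)$. Then $X_n=U_nH_nV_n$ has a bi-invariant density $\phi_n$, and norm at most $R=\|a\|+1$. For every finite family $y$ of projections in $\Mc^\omega$ and every $\Oc$, there is $b>0$ such that, for large $n$,
\begin{equation}\label{eq:conc}
\Pb\bigl(X_n\notin\Gamma_n(y,\Oc,R)\bigr)\le e^{-bn^2}.
\end{equation}
Indeed, we may approximate $y$ in joint distribution with $x$ by projections in $\Mc$, and these by $*$--polynomials in $u$ and a finite subset of $\Ac$ containing $a$. Choose matrix approximants for this subset. After a change tending to zero in $\|\cdot\|_2$, the approximant $a_n$ of $a$ has singular values $H_n$. Conjugate the approximants by $V_n$, and approximate $u$ by $U_n$. Then $U_nV_n^*a_nV_n$ has the law of $X_n$. So~\eqref{eq:conc} follows from asymptotic freeness~\cite{V} and concentration of measure on unitary groups~\cite{MM}.

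Use Notation~\ref{not:blocks} with three blocks, where $n_1=\lfloor sn\rfloor$ and $n_2=\lfloor mn\rfloor$. Let $T_n\in\pf$ have density
\[
v_n\phi_n(A)\prod_{i<j}|\det A_i|^{2n_j}.
\]
By~\eqref{eq:qr}, this is the triangular factor in a block QR decomposition of $X_n$. Thus $T_n^*T_n$ has the law of $X_n^*X_n$. The law of $T_n$ is unchanged by left and right multiplication by block diagonal unitaries.

\begin{claim}
The matrices $T_n$ model $x$ in $\Mc^\omega$.
\end{claim}
\begin{proof}
Put $\mathcal J(A)=\prod_{i<j}|\det(1-A_j\otimes A_i^{-1})|^2$. By~\eqref{eq:schur}, every conjugation invariant Borel set $\mathcal E$ satisfies
\[
\Eb\bigl(1_{\mathcal E}(T_n)\mathcal J(T_n)\bigr)\le3^n\,\Pb(X_n\in\mathcal E).
\]
In particular, $\Eb\log^+\mathcal J(T_n)\le\log(1+3^n)$. Multiply the block rows of $T_n$ by independent uniform phases. This does not change its law, and by subharmonicity the average of $\log\mathcal J$ over the phases is nonnegative. Hence $\Eb\log^-\mathcal J(T_n)=O(n)$. For $\mathcal E$ the complement of $\Gamma_n(y,\Oc,R)$, we deduce from~\eqref{eq:conc} that
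\[
\Pb(T_n\in\mathcal E)\le\Pb\bigl(\mathcal J(T_n)<e^{-bn^2/2}\bigr)+3^ne^{-bn^2/2}\longrightarrow0.\qedhere
\]
\end{proof}

We now identify the diagonal blocks $A_1,A_2$ of $T_n$, which are bi-invariant. Let $Y$ be the upper left corner of $T_n^*T_n$ of size $n_1+n_2$. Its law is invariant under unitary conjugation. The upper left block of $Y$ is $A_1^*A_1$, and the lower right block of $Y^{-1}$ is $(A_2^*A_2)^{-1}$.

Compression by a free projection of trace $t$ replaces an $S$--transform $S(z)$ by $S(tz)$, and inversion replaces it by $1/S(-1-z)$. The limit distribution of $Y$ is supported away from zero. Indeed, a spectral projection $1_{[0,\eta]}(a^*a)$ has trace less than $1-s-m$ for small $\eta$, and so makes a positive angle with a free projection of trace $s+m$. Applying the two rules, the spectral distributions of $A_1^*A_1$ and $A_2^*A_2$ converge in probability to measures with $S$--transforms $S(sz)$ and $S(-s+mz)$. So $A_1$ and $A_2$ converge in $*$--distribution, in probability, to R--diagonal elements. By~\eqref{eq:HL}, their Brown measures are carried by $\{|z|>\rho(s)\}$ and $\{\rho(s+m)<|z|\le\rho(s)\}$, respectively.

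Take any sequence of realizations along which these convergences hold and $T_n$, together with some projections, converges to $(x,y)$. In the ultraproduct, the first block projection and the sum of the first two are invariant, and have traces $s$ and $s+m$. By the maximality of Haagerup--Schultz projections, they equal $r_s$ and $r_{s+m}$. Thus the second block projection represents $e$, and $A_2$ represents $exe$. If the projections $y$ lie below $e$, their approximants can be moved into the second block. It follows that the matrices $A_2$, indexed by their size, model $exe$ in $e\Mc^\omega e$.
\end{proof}

\begin{prop}\label{prop:thin}
For fixed $s\in(0,t_0)$ and all sufficiently small $m>0$, the operator $exe$ of Proposition~\ref{prop:radial} has a convex model in $e\Mc^\omega e$.
\end{prop}
\begin{proof}
Scale $x$ so that $S(-s)=1$. Then $\sigma$ has mean $1$. Put $\beta=(1/S)'(-s)>0$ and $\eps=\sqrt{\beta m}$, and use the coordinate $\xi$ given by $t=1+\eps\xi$. The function
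\[
g(\xi)=\eps\int\frac{t'\,d\sigma(t')}{t-t'}
\]
is the Cauchy transform, in this coordinate, of the probability measure $t'\,d\sigma(t')$. For large $\xi$, the definition of the $S$--transform gives $t=(1+\eps/g)/S(-s+\eps g/\beta)$. That is,
\[
\xi=\Phi(g),\qquad\Phi(g)=g^{-1}+g+\eps\,h_\eps(g),
\]
where $h_\eps$ is holomorphic and bounded on $|g|<11$, uniformly for small $\eps$, and is real on the real axis. For $|g|\le10$, we have
\begin{equation}\label{eq:Im}
\operatorname{Im}\Phi(g)=\bigl(1-|g|^{-2}+O(\eps)\bigr)\operatorname{Im}g.
\end{equation}
On the upper half-plane, $\operatorname{Im}g(\xi)<0$. By~\eqref{eq:Im}, analytic continuation from infinity cannot reach a point with $|g|=2$. Hence $|g(\xi)|<2$ and $\Phi(g(\xi))=\xi$ throughout the upper half-plane. In particular, $\sigma$ has a density. By~\eqref{eq:Im} again, a nonreal boundary value of $g$ has modulus $1+O(\eps)$, and can occur only for $|\xi|\le2+O(\eps)$.

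For complex $|\xi|\le5$, Rouch\'e's theorem shows that $\Phi(g)=\xi$ has exactly two roots $g_1,g_2$ in $|g|<10$. The functions
\[
g_1+g_2=\xi+O(\eps),\qquad(g_1-g_2)^2=\xi^2-4+O(\eps)
\]
are holomorphic in $\xi$. Thus the roots are nonreal precisely on one interval of real $\xi$, contained in $[-3,3]$. The density of $\sigma$ is H\"older continuous and supported on this interval, where
\[
2\,\mathrm{p.v.}\!\int\frac{d\sigma(t')}{t-t'}=\frac{2+(g_1+g_2)/\eps}t=\eps^{-2}\Bigl(1-\frac1t\Bigr)+\frac{2+(g_1+g_2-\xi)/\eps}t.
\]
The last term and its derivative in $\xi$ are $O(1)$ on $[-4,4]$. Multiply it by a fixed smooth function of $\xi$, equal to $1$ on $[-3,3]$ and supported in $[-4,4]$, and let $\psi(t)$ be a primitive of the product. Then $\psi'=O(1)$ and $\psi''=O(1/\eps)$, and both vanish for $|t-1|>4\eps$. For small $\eps$, the function
\[
v(t)=\eps^{-2}(t-\log t)+\psi(t)
\]
is therefore convex on $(0,\infty)$. The $C^1$ function $v(t)-2\int\log|t-t'|\,d\sigma(t')$ is constant on the support of $\sigma$ and convex on either side of it, so it is minimal on the support. Hence $\sigma$ is the equilibrium measure of $v$.

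Let $X_n'$ have density proportional to $\exp(-n\Tr v(X^*X))$. The eigenvalues of $X_n'^*X_n'$ have density proportional to
\[
\prod_{i<j}(t_i-t_j)^2e^{-n\sum_iv(t_i)}.
\]
By the standard theory of these ensembles (\cite[\S5.5]{HP}, \cite[\S2.6]{AGZ}), their empirical distribution converges in probability to $\sigma$, and the largest is bounded by a constant with probability tending to one. Write $X_n'=U_nH_n'V_n$, and write the model from Proposition~\ref{prop:radial} as $U_nH_nV_n$, with the same unitaries and with ordered singular values. Then $\|H_n-H_n'\|_2\to0$ in probability. So $X_n'$ also models $exe$ in $e\Mc^\omega e$.

Finally, the density of $X_n'$ has the form in Definition~\ref{def:model}, with $\alpha=\eps^{-2}$ and
\[
W_n(X)=\tfrac12\Tr w\begin{pmatrix}0&X\\X^*&0\end{pmatrix},\qquad w(r)=\eps^{-2}r^2+\psi(r^2).
\]
Here $w''=2\eps^{-2}+O(\eps^{-1})$. The trace of a convex function of a self-adjoint matrix is convex, so we may take $\kappa=\eps^{-2}/2$ and $\kappa'=2\eps^{-2}$.
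\end{proof}

\section{The invariant subspaces of an R--diagonal operator}
\label{sec:main}

We keep the setting~\eqref{eq:setting}. Let $p_{\ker}$ be the projection onto $\ker x$, and let $\mu'$ be the restriction of $\mu$ to $\Cpx\setminus\{0\}$. Since $p_{\ker}\le P(\{0\})$ and both have trace $1-t_0$, they are equal.

\begin{thm}\label{thm:main}
Let $x\in\Mc$ be as in~\eqref{eq:setting}.
\begin{enumerate}
\item For every measure $\nu$ with $0\le\nu\le\mu'$, there is exactly one invariant projection $p(\nu)\in\Mc^\omega$ whose measure is $\nu$. It lies in $W^*(x)$ and is a strong limit of Haagerup--Schultz projections.
\item We have $p(\nu)\le p(\nu')$ if and only if $\nu\le\nu'$. The map $\nu\mapsto p(\nu)$ is a homeomorphism onto its range, for the weak topology and the norm $\|\cdot\|_2$.
\item The elements of $\Lat_\Mc(x)$ are exactly the projections $f\vee p(\nu)$, where $f\in\Mc$ is a subprojection of $p_{\ker}$. The pair $(f,\nu)$ is unique.
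\item In every faithful normal representation of $W^*(x)$, the hyperinvariant subspaces of $x$ are exactly the ranges of the projections $p(\nu)$ and $p_{\ker}\vee p(\nu)$.
\end{enumerate}
\end{thm}
\begin{proof}
We begin with uniqueness. Let $p,q\in\Lat_{\Mc^\omega}(x)$ have the same measure $\nu\le\mu'$. Take $s$, $m$ and $e$ as in Proposition~\ref{prop:thin}, and put $B=\{\rho(s+m)<|z|\le\rho(s)\}$. By Lemma~\ref{lem:lattice}, the projections
\[
(p_B\vee r_s)-r_s\qquad\text{and}\qquad(q_B\vee r_s)-r_s
\]
lie below $e$, are invariant for $exe$, and both have measure $\nu|_B$. The Brown measure of $exe$ has a bounded density, so Theorem~\ref{thm:convex} shows that they are equal. Using Lemma~\ref{lem:lattice} again,
\[
p_B=(p_B\vee r_s)_B=(q_B\vee r_s)_B=q_B.
\]
The admissible intervals $[s,s+m]$ form a Vitali cover of $(0,t_0)$. So countably many of the annuli $B$ carry $\mu'$, and $p=q$ by Lemma~\ref{lem:lattice}(ii).

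Next, suppose that $p_k\in\Lat_\Mc(x)$ and that the measures $\nu_{p_k}\le\mu'$ converge weakly to $\nu$. By Lemma~\ref{lem:limit} and uniqueness, any two subsequences represent the same element of $\Mc^\omega$. Hence $(p_k)$ is Cauchy in $\|\cdot\|_2$. Its limit is an invariant projection in $\Mc$ with measure $\nu$.

Now let $q\in\Lat_\Mc(x)$ and $\nu\le\nu_q\le\mu'$. Since $\nu_q$ has no atoms, there are Borel sets $B_k$ such that $\nu_q(B_k\cap Q)=\nu(Q)$ for every square $Q$ of a grid of mesh $1/k$. Then $\nu_q|_{B_k}\to\nu$ weakly. By the preceding paragraph, $q_{B_k}$ converges to an invariant projection below $q$ with measure $\nu$. Taking $q=P(\Cpx\setminus\{0\})$ proves~(i). Taking $q=p(\nu')$ proves the nontrivial implication about order in~(ii). The preceding paragraph also shows that $\nu\mapsto p(\nu)$ is continuous. Its domain is compact and it is injective, so~(ii) follows.

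For~(iii), every subprojection of $p_{\ker}$ is invariant, and every invariant $p$ equals $p_{\{0\}}\vee p_{\Cpx\setminus\{0\}}$. By Lemma~\ref{lem:lattice}, the two terms of such a join are determined by $p$.

For~(iv), strong limits and joins of hyperinvariant projections are hyperinvariant. So the listed subspaces are hyperinvariant. Conversely, a hyperinvariant projection $p$ lies in $W^*(x)$, and $f=p\wedge p_{\ker}$ is hyperinvariant too. Suppose that $\xi\ne0$ lies in the range of $f$. We must show that $f=p_{\ker}$.

The operator $x$ is injective on the range of $P(\Cpx\setminus\{0\})$, and so, by finiteness, maps it onto a dense subspace of itself. Comparing traces, $P(\Cpx\setminus\{0\})$ is the range projection of $x$. Thus $\xi$ is not in the closure of the range of $x$, and there is $\eta\in\ker x^*$ with $\langle\xi,\eta\rangle=1$. For any $\zeta\in\ker x$, the rank one operator $\langle\,\cdot\,,\eta\rangle\zeta$ commutes with $x$ and sends $\xi$ to $\zeta$. Hence $f=p_{\ker}$.
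\end{proof}

All atomless standard probability spaces are isomorphic, so the lattice does not depend on the distribution of $|x|$.

\begin{cor}
Let $x$ be a nonnormal R--diagonal operator with trivial kernel. Then $\Lat_{W^*(x)}(x)$ coincides with the lattice of hyperinvariant projections of $x$. It is compact in $\|\cdot\|_2$, the Haagerup--Schultz projections are dense in it, and it is isomorphic to
\[
\{\phi\in L^\infty[0,1]\mid0\le\phi\le1\}.
\]
\end{cor}

For a circular free Poisson operator, the family of~\cite{DH1} consists of the projections $p(\nu)$ with $\nu$ the restriction of $\mu$ to a disk centered at zero. We end with an application in which the ambient algebra is given in advance, and with two examples showing the limits of the theorem.

\begin{example}
Let $u_1,\ldots,u_k$, $k\ge2$, be the canonical generators of the free group factor $L(F_k)$. Then
\[
x=u_1+\cdots+u_k=u_1(1+u_1^*u_2+\cdots+u_1^*u_k)
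\]
has the form~\eqref{eq:setting}, with $\Ac=L(F_{k-1})$. The distribution of $|x|$ has no atoms. So the invariant projections of $x$ in all of $L(F_k)$ correspond bijectively to the measures dominated by its Brown measure.
\end{example}

\begin{example}
If $|x|$ is a nonzero scalar, then $W^*(x)$ is abelian and the invariant projections in it are the spectral projections of $x$. Only the measures $\mu|_B$ occur, so the existence assertion fails.

Uniqueness cannot hold in an arbitrary finite von Neumann algebra containing $x$. In $\Mc\otimes M_2$, every projection $1\otimes f$ with $f$ of rank one is invariant for $x\otimes1$ and has measure $\mu/2$.
\end{example}

\begin{thebibliography}{99}

\bibitem{AGZ} G.W. Anderson, A. Guionnet and O. Zeitouni, \emph{An Introduction to Random Matrices}, Cambridge University Press, 2010.

\bibitem{BV} H. Bercovici and D. Voiculescu, Superconvergence to the central limit and failure of the Cram\'er theorem for free random variables, \emph{Probab. Theory Related Fields} 103 (1995).

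\bibitem{Br} L.G. Brown, Lidskii's theorem in the type II case, in \emph{Geometric Methods in Operator Algebras (Kyoto, 1983)}, Longman, 1986.

\bibitem{DH1} K. Dykema and U. Haagerup, Invariant subspaces of Voiculescu's circular operator, \emph{Geom. Funct. Anal.} 11 (2001).

\bibitem{DH2} K. Dykema and U. Haagerup, DT--operators and decomposability of Voiculescu's circular operator, \emph{Amer. J. Math.} 126 (2004).

\bibitem{DH3} K. Dykema and U. Haagerup, Invariant subspaces of the quasinilpotent DT--operator, \emph{J. Funct. Anal.} 209 (2004).

\bibitem{DK} K. Dykema and A. Krishnaswamy-Usha, Angles between Haagerup--Schultz projections and spectrality of operators, arXiv:1907.10685.

\bibitem{HL} U. Haagerup and F. Larsen, Brown's spectral distribution measure for R--diagonal elements in finite von Neumann algebras, \emph{J. Funct. Anal.} 176 (2000).

\bibitem{HS} U. Haagerup and H. Schultz, Invariant subspaces for operators in a general II$_1$--factor, \emph{Publ. Math. Inst. Hautes \'Etudes Sci.} 109 (2009).

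\bibitem{HP} F. Hiai and D. Petz, \emph{The Semicircle Law, Free Random Variables and Entropy}, Amer. Math. Soc., 2000.

\bibitem{J} K. Jung, The rank theorem and $L^2$--invariants in free entropy: global upper bounds, preprint, 2016.

\bibitem{Ki} B. Kirchheim, Rectifiable metric spaces: local structure and regularity of the Hausdorff measure, \emph{Proc. Amer. Math. Soc.} 121 (1994).

\bibitem{MM} E. Meckes and M. Meckes, Spectral measures of powers of random matrices, \emph{Electron. Commun. Probab.} 18 (2013).

\bibitem{NS} A. Nica and R. Speicher, R--diagonal pairs: a common approach to Haar unitaries and circular elements, \emph{Fields Inst. Commun.} 12 (1997).

\bibitem{O} OpenAI, Invariant-projection counterexamples for every irrational rotation, preprint, 2026.

\bibitem{Sc} H. Schultz, Brown measures of sets of commuting operators in a type II$_1$ factor, \emph{J. Funct. Anal.} 236 (2006).

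\bibitem{Sn} P. \'Sniady, Inequality for Voiculescu's free entropy in terms of Brown measure, arXiv:math/0112289.

\bibitem{SS} P. \'Sniady and R. Speicher, Continuous family of invariant subspaces for R--diagonal operators, \emph{Invent. Math.} 146 (2001).

\bibitem{Sz} S. Szarek, Metric entropy of homogeneous spaces, \emph{Banach Center Publ.} 43 (1998).

\bibitem{V} D. Voiculescu, A strengthened asymptotic freeness result for random matrices with applications to free entropy, \emph{Internat. Math. Res. Notices} (1998).

\end{thebibliography}

\end{document}
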